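\documentclass[12pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm,esint}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\sys}{\mathrm{sys}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\rs}{\rho_{\mathrm{sys}}}
\newcommand{\SO}{\mathrm{SO}(n)}
\newcommand{\Sym}{\mathrm{Sym}_n}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\dist}{dist}

\newtheorem{mainthm}{\sc Theorem}
\newtheorem{mainprop}{\sc Proposition}
\newtheorem{maincor}{\sc Corollary}
\newtheorem{thm}{\sc Theorem}[section]
\newtheorem{lem}[thm]{\sc Lemma}

\begin{document}

\title{Flat tori as local maximizers of the systolic ratio}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We attach to every extreme lattice a number $\sigma$, defined by its minimal vectors. If $\sigma>1/2$, the corresponding flat torus maximizes the systolic ratio among all $C^0$-close Riemannian metrics. If $\sigma<1/2$, it is not even a $C^\infty$-local maximizer. It follows that: (i) the irreducible root lattices and the Leech lattice give strict local maximizers, (ii) Loewner's inequality with the Hermite constant holds for all metrics that are bi-Lipschitz close to flat ones, in dimensions up to 8 and in dimension 24, (iii) Voronoi's description of the local maximizers does not extend from flat to Riemannian tori.
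\end{abstract}

\section*{Introduction}

\subsection*{Systolic geometry of tori}

The systole $\sys(g)$ of a Riemannian metric $g$ on the $n$-torus, $n\geq 2$, is the least length of a non-contractible loop, and its systolic ratio is
\[
\rs(g):=\frac{\sys(g)^n}{\vol(g)}.
\]
For flat metrics, maximizing $\rs$ is the lattice packing problem. The maximum is $\gamma_n^{n/2}$, where $\gamma_n$ is the Hermite constant, and the lattices giving local maximizers are called extreme. Loewner showed that for $n=2$ no curved metric does better than the best flat one, see \cite{pu}.

In higher dimensions, $\rs$ is bounded by a theorem of Gromov \cite{gro83}. The classical question of whether flat metrics are optimal is recorded for instance by El Mir and Lafontaine \cite{el1}, who gave a negative answer for the closed flat three-manifolds other than the torus \cite{el1,el2}. This paper is about the local form of the question: \emph{can the flat torus of a densest lattice, or of any extreme lattice, be improved by a small Riemannian perturbation?} To our knowledge, no flat torus of dimension at least three was known to be a local maximizer in any $C^k$-topology.

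The closest earlier results are of two kinds. First, Loewner's averaging argument shows that a flat metric is optimal in its conformal class. Second, Gromov \cite{gro99}, using work of Burago and Ivanov \cite{bi}, proved the bound $\gamma_n^{n/2}$ for all metrics when the systole is replaced by the \emph{stable} systole; see also \cite{bcik,crk}. The stable systole is computed with real cycles and may be smaller than the systole, even for metrics close to a flat one. We shall see that this difference can change the answer to the local question.

\subsection*{From Zoll flows to flat tori}

Abbondandolo and Benedetti \cite{ab}, following work of \'Alvarez Paiva and Balacheff \cite{apb}, proved that Zoll contact forms are local maximizers of the systolic ratio. Their proof has three parts. A normal form replaces the perturbed flow by a fibration into circles. A variational principle bounds the systole by the action $S$ of these circles. A volume formula expresses the volume in terms of $S$.

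We carry this scheme over to flat tori, whose geodesic flow is not Zoll. Each minimal vector $k$ of the lattice gives a circle fibration of the torus, and hence a function $S_k$. Since these circles fill only a small part of the unit tangent bundle, the volume formula has a quadratic remainder, whose sign depends on the lattice.

Let us introduce the invariant that governs this sign. Let $\Lambda\subset\R^n$ be a lattice whose shortest non-zero vectors have length 1, and let $\M$ contain one vector out of each pair $\pm k$ of these. Denote by $g_0$ the Euclidean metric on $T:=\R^n/\Lambda$ and by $\Sym$ the space of symmetric matrices, with the Frobenius norm. We write $h[k]:=hk\cdot k$. A \emph{weight} is an element of the compact convex set
\[
\W:=\Big\{w\in[0,\infty)^{\M}\ \Big|\ \sum_{k\in\M}w_k\,k\otimes k=I\Big\}.
\]
The lattice is \emph{perfect} if the matrices $k\otimes k$ span $\Sym$, and \emph{eutactic} if some weight has only positive entries. By Voronoi's theorem, it is extreme if and only if it is perfect and eutactic, see \cite{mar}. Bavard \cite{bav} extended this theorem to other finite dimensional families of metrics.

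We call $(\xi,h)\in S^{n-1}\times\Sym$ a \emph{test pair} if
\[
h\xi=0\qquad\mbox{and}\qquad h[k]=0\quad\forall\,k\in\M\cap\xi^\perp .
\]
For a weight $w$ and a test pair we set
\[
D_w(\xi,h):=\frac14(\tr h)^2+\sum_{k\in\M\setminus\xi^\perp}w_k\Big(|hk|^2+\frac{h[k]^2}{4(\xi\cdot k)^2}\Big),
\]
and we define the \emph{stiffness} of an extreme lattice as
\[
\sigma(\Lambda):=\sup_{w\in\W}\ \inf\big\{D_w(\xi,h)\ \big|\ (\xi,h)\mbox{ test pair},\ |h|=1\big\}.
\]
A test pair describes a perturbation of $g_0$ that oscillates in the direction $\xi$ with amplitude $h$. The sum in $D_w$ measures how much the systolic loops that cross the wave fronts can shorten by bending. Loops that are parallel to the fronts gain nothing.

\subsection*{The main results}

\begin{mainthm}[Local systolic maximality of flat tori]\label{main1}
Let $\Lambda$ be an extreme lattice.
\begin{enumerate}
\item[(i)] If $\sigma(\Lambda)>1/2$, there is $\epsilon>0$ such that every smooth Riemannian metric $g$ on $T$ with $\|g-g_0\|_{C^0}<\epsilon$ satisfies
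\[
\rs(g)\leq\rs(g_0).
\]
Equality holds precisely when $g$ is isometric to a constant multiple of $g_0$.
\item[(ii)] If $\sigma(\Lambda)<1/2$, there is a smooth path of real-analytic metrics $g_t$ starting at $g_0$ such that $\rs(g_t)>\rs(g_0)$ for all small $t>0$.
\end{enumerate}
\end{mainthm}

The theorem does not decide the case $\sigma(\Lambda)=1/2$, and it makes no assertion about metrics that are far from flat. Statement (i) requires no control on derivatives, whereas the result for Zoll contact forms holds in the $C^2$-topology and fails in the $C^1$-topology \cite{abe}.

The three ingredients of the proof of (i) are stated next. Metrics on $T$ are identified with $\Sym$-valued functions. Integrals and $L^p$-norms on $T$ refer to the Lebesgue measure normalized to have mass one, and $\bar h:=\int_T h$. We denote by $P$ the orthogonal projection of $L^2(T,\Sym)$ onto the subspace of divergence-free fields.

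\begin{mainthm}[Normal form]\label{main2}
For every $\theta>0$ there is $\epsilon>0$ with the following property. If $g$ is a smooth metric on $T$ with $\|g-g_0\|_{C^0}<\epsilon$, then there is a bi-Lipschitz homeomorphism $u:T\to T$, homotopic to the identity, such that $u_*g=I+h$ with
\[
\|h\|_{L^\infty}\leq\theta,\qquad \|h-Ph\|_{L^2}\leq\theta\,\|h\|_{L^2}.
\]
\end{mainthm}

This is an approximate version of Ebin's slice theorem \cite{ebin} for the $C^0$-topology.

For $k\in\M$, let $\pi_k:T\to B_k$ be the quotient map of the free circle action by translations in the direction $k$. We bend its fibers by a map $\id+\eta$, where $\eta:T\to\R^n$. Writing $\adj$ for the adjugate matrix, we set
\[
L_k(g,\eta):=\int_T\big|\adj(I+D\eta)\,k\big|_g .
\]

\begin{mainprop}[Variational principle]\label{prop1}
Let $g$ and $\eta$ be smooth, and let $S_k(b)$ be the $g$-length of the fiber of $\pi_k\circ(\id+\eta)$ over $b\in B_k$. Then $S_k\geq\sys(g)$ almost everywhere, and the mean of $S_k$ is $L_k(g,\eta)$. Moreover,
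\[
\sys(g)\leq L_k(u_*g,\eta)
\]
for every $\eta\in W^{1,n}(T,\R^n)$ and every bi-Lipschitz homeomorphism $u$ of $T$ that is homotopic to the identity.
\end{mainprop}

Given $h\in\Sym$ and a matrix $N$, let $Z:=(\tr N)k-Nk$ and let $Z^\perp$ be its component orthogonal to $k$. We define the quadratic forms
\[
\begin{split}
p_k(h,N)&:=\frac14h[k]^2-h[k]\,(Z\cdot k)-2\,hk\cdot Z^\perp-|Z^\perp|^2,\\
Q_w\big(h,(N_k)_{k\in\M}\big)&:=\frac14(\tr h)^2-\frac12|h|^2+\sum_{k\in\M}w_k\,p_k(h,N_k).
\end{split}
\]

\begin{mainprop}[Volume formula]\label{prop2}
Let $w\in\W$, let $\|h\|_{L^\infty}\leq1/2$, and let $\eta_k\in W^{1,3n}(T,\R^n)$ for $k\in\M$. Then the numbers $L_k:=L_k(I+h,\eta_k)$ satisfy
\begin{align}
L_k&=1+\frac12\bar h[k]-\frac12\int_Tp_k(h,D\eta_k)+O(\mathcal R),\label{length}\\
\frac{\vol(I+h)}{\vol(g_0)}&=1+\sum_{k\in\M}w_k(L_k-1)+\frac12\int_TQ_w\big(h,(D\eta_k)\big)+O(\mathcal R),\label{volume}
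\end{align}
where $\mathcal R:=\int_T|h|^3+\sum_k\int_T(|D\eta_k|^3+|D\eta_k|^{3n})$ and the implied constants depend only on $\Lambda$.
\end{mainprop}

These statements fit together as follows. Suppose that $g$ has the volume of $g_0$ and systole at least 1. By Proposition \ref{prop1}, the sum in (\ref{volume}) is non-negative for every choice of the $\eta_k$, and by (\ref{length}) and perfection it controls $\bar h$. When $\sigma(\Lambda)>1/2$, we can choose the $\eta_k$, by applying singular integral operators to $h$, so that the integral of $Q_w$ controls $Ph-\bar h$. Theorem \ref{main2} makes the rest of $h$ negligible. Then (\ref{volume}) forces $h=0$. The details are in Section \ref{syssec}, and statement (ii) is proved in Section \ref{oscsec}.

\subsection*{Three applications of Theorem \ref{main1}}

\paragraph{Classical lattices.} A finite subset of $S^{n-1}$ is a spherical 7-design if every polynomial of degree at most 7 has the same mean on it as on the sphere.

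\begin{maincor}\label{cor1}
The conclusion of Theorem \ref{main1} (i) holds for the following lattices, rescaled to have minimal length 1:
\begin{enumerate}
\item[(a)] the root lattices $A_n$ $(n\geq2)$, $D_n$ $(n\geq4)$, $E_6$, $E_7$ and $E_8$;
\item[(b)] every lattice whose minimal vectors form a spherical 7-design;
\item[(c)] every lattice that contains one of the above with finite index and has the same minimal length.
\end{enumerate}
\end{maincor}

Case (b) includes the Leech lattice and all extremal even unimodular lattices of dimension congruent to 0 or 8 modulo 24, see \cite{ven}. Case (c) includes the laminated lattice $\Lambda_9\supset D_9$, which is a densest lattice in dimension nine by \cite{dw}.

\paragraph{Loewner's inequality near flat metrics.} In the next statement, the flat metric is arbitrary.

\begin{maincor}\label{cor2}
Let $n\leq8$ or $n=24$. There is $\epsilon_n>0$ such that, if a smooth metric $g$ on the $n$-torus satisfies $g'\leq g\leq(1+\epsilon_n)g'$ for some flat metric $g'$, then
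\[
\sys(g)^n\leq\gamma_n^{n/2}\,\vol(g).
\]
Equality holds precisely when $g$ is the flat metric of a densest lattice.
\end{maincor}

\paragraph{The limits of Voronoi's criterion.} Finally, both cases of Theorem \ref{main1} occur.

\begin{maincor}\label{cor3}
In every odd dimension $n\geq9$ there is an extreme lattice whose flat torus is not a local maximizer of $\rs$ in the $C^\infty$-topology.
\end{maincor}

The corollaries are proved in Section \ref{latsec}.

\numberwithin{equation}{section}

\section{Some tools from analysis}

The letter $C$ denotes constants that may depend on $\Lambda$ and on objects chosen in terms of $\Lambda$, but not on $g$, $\epsilon$, $\theta$ or the integer $J$ below. We use the convention $(a\otimes b)x=(b\cdot x)a$. Functions on $T$ are expanded in the exponentials $e^{i\zeta\cdot x}$ with $\zeta\in2\pi\Lambda^*$. For $\zeta\neq0$ we write $\xi=\zeta/|\zeta|$, and $\Pi_\xi$ denotes the orthogonal projection onto $\xi^\perp$.

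\begin{lem}\label{mult}
Let $B:S^{n-1}\to\mathrm{Hom}(\Sym,\R^n)$ be smooth and odd. For every $h\in L^\infty(T,\Sym)$ there is $\eta:T\to\R^n$ such that $\widehat{D\eta}(\zeta)=\big(B(\xi)\hat h(\zeta)\big)\otimes\xi$ for $\zeta\neq0$ and
\[
\|D\eta\|_{L^p}\leq C_{B,p}\|h\|_{L^p}\qquad\forall\,p\in(1,\infty).
\]
\end{lem}

\begin{proof}
Set $\hat\eta(\zeta):=-i|\zeta|^{-1}B(\xi)\hat h(\zeta)$ and $\hat\eta(0):=0$. Then $\eta$ is real because $B$ is odd. The map $h\mapsto D\eta$ is a Fourier multiplier whose symbol is smooth away from the origin and homogeneous of degree zero. Such multipliers are bounded on $L^p(T)$ for $1<p<\infty$, see \cite[Chapters VI and VII]{sw}.
\end{proof}

The projection $P$ fixes the constants and replaces $\hat h(\zeta)$ by $\Pi_\xi\hat h(\zeta)\Pi_\xi$. We have $h-\Pi_\xi h\Pi_\xi=v\otimes\xi+\xi\otimes v$ with $v=h\xi-\frac12h[\xi]\,\xi$. Hence Lemma \ref{mult} gives us a vector field $X$ with
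\begin{equation}\label{gauge}
h-Ph=DX+DX^T,\qquad\|DX\|_{L^4}\leq C\|h\|_{L^4}.
\end{equation}

For a $\Lambda$-periodic function $f$ on $\R^n$, let $Mf(x)$ be the supremum of $(\fint_B|f|^{3/2})^{2/3}$ over the open balls $B$ containing $x$. This function is periodic and lower semicontinuous, and the Hardy--Littlewood theorem with exponent $4/3$ gives
\begin{equation}\label{maximal}
\|Mf\|_{L^2(T)}\leq C\|f\|_{L^2(T)}.
\end{equation}

We also need the rigidity estimate of Friesecke, James and M\"uller \cite[Theorem 3.1]{fjm}. For exponents other than 2, see \cite[Section 2.4]{cosc}.

\begin{thm}\label{rigid}
Let $1<q<\infty$. For every ball $B\subset\R^n$ and every $u\in W^{1,q}(B,\R^n)$ there is $R\in\SO$ with
\[
\|Du-R\|_{L^q(B)}\leq C(n,q)\,\|\dist(Du,\SO)\|_{L^q(B)}.
\]
\end{thm}

Let $\U$ be the set of maps $u:\R^n\to\R^n$ with $u-\id\in W^{1,2}(T,\R^n)$.

\begin{lem}\label{bilip}
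There is $\delta_0>0$ such that every Lipschitz map $u\in\U$ with $\dist(Du,\SO)\leq\delta_0$ almost everywhere is a 2-bi-Lipschitz homeomorphism of $\R^n$. In particular, it induces a bi-Lipschitz homeomorphism of $T$ homotopic to the identity.
\end{lem}

\begin{proof}
Apply Theorem \ref{rigid} with $q=2n$ and Morrey's inequality on the ball with diameter $[x,y]$. We get $|u(x)-u(y)-R(x-y)|\leq C\delta_0|x-y|$ for some $R\in\SO$, which gives the bi-Lipschitz bound when $C\delta_0\leq1/2$. The image of $u$ is then closed, and it is open by invariance of domain.
\end{proof}

\section{Normal form for metrics close to a flat one}

Let $g$ be a smooth metric with $\|g-g_0\|_{C^0}<\epsilon\leq1/2$. The homeomorphism of Theorem \ref{main2} will be an almost minimizer on $\U$ of
\[
E(u):=\int_Td_u^2,\qquad d_u:=\dist\big(Du\,g^{-1/2},\SO\big).
\]
This is the energy of non-Euclidean elasticity, see \cite{lp}. Note that
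\begin{equation}\label{compare}
\dist(Du,\SO)\leq C(d_u+\epsilon),\qquad d_u\leq C\big(\dist(Du,\SO)+\epsilon\big).
\end{equation}
The following lemma adapts the Lipschitz truncation of Acerbi and Fusco \cite{af}, with the level chosen by a pigeonhole argument as in \cite{dms}.

\begin{lem}\label{trunc}
For every smooth $u\in\U$ and every integer $J\geq1$ there is a Lipschitz map $\tilde u\in\U$ with
\[
\|d_{\tilde u}\|_{L^\infty}\leq C\,2^J\epsilon,\qquad E(\tilde u)\leq\Big(1+\frac CJ\Big)E(u).
\]
\end{lem}

\begin{proof}
Summing a geometric series and using (\ref{maximal}), we find
\[
\sum_{j=1}^J(2^j\epsilon)^2\,\big|\{Md_u>2^j\epsilon\}\big|\leq\frac43\|Md_u\|_{L^2}^2\leq C E(u),
\]
where the measures are taken in $T$. Hence there is $\lambda\in[\epsilon,2^J\epsilon]$ such that the open periodic set $\Omega:=\{Md_u>\lambda\}$ satisfies
\begin{equation}\label{bad}
\lambda^2|\Omega|\leq CE(u)/J.
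\end{equation}
If $\Omega=\R^n$, then $\tilde u=\id$ has the required properties, because $d_{\id}\leq C\epsilon$. Otherwise, let $r(x)$ be the distance from $x$ to the complement of $\Omega$ and set
\[
\tilde u(x):=\fint_{|y|<1}u\big(x+r(x)y\big)\,dy .
\]
The function $r$ is periodic and 1-Lipschitz, so $\tilde u$ is a Lipschitz element of $\U$. Wherever $r$ is differentiable,
\begin{equation}\label{deriv}
D\tilde u(x)=\fint_{|y|<1}Du\big(x+r(x)y\big)\big(I+y\otimes\nabla r(x)\big)\,dy .
\end{equation}
If $x\notin\Omega$, this equals $Du(x)$, and hence $d_{\tilde u}(x)=d_u(x)\leq Md_u(x)\leq\lambda$.

If $x\in\Omega$, the ball of radius $2r(x)$ about $x$ meets the complement of $\Omega$, so the mean of $d_u^{3/2}$ on it is at most $\lambda^{3/2}$. By (\ref{compare}) and Theorem \ref{rigid} with $q=3/2$, there is $R\in\SO$ such that the mean of $|Du-R|$ on the ball of radius $r(x)$ about $x$ is at most $C\lambda$. Replacing $Du$ by $R$ on the right-hand side of (\ref{deriv}) gives $R$, because $y$ has mean zero. Therefore $|D\tilde u(x)-R|\leq C\lambda$ and $d_{\tilde u}(x)\leq C\lambda$.

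This proves the first bound and shows that $E(\tilde u)\leq E(u)+C\lambda^2|\Omega|$. The second bound follows from (\ref{bad}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Fix $J$ and set $\delta:=2^J\epsilon$. We assume that $\delta$ is so small that, by (\ref{compare}), Lemma \ref{bilip} applies to the maps given by Lemma \ref{trunc}. Let $m:=\inf_{\U}E$. By density, $m$ is also the infimum over smooth maps.

Suppose first that $m=0$. Lemma \ref{trunc} gives 2-bi-Lipschitz maps $u_j\in\U$ with $E(u_j)\to0$. After adding constants and passing to a subsequence, they converge uniformly to a bi-Lipschitz map $u\in\U$, and $Du_j\rightharpoonup Du$ weakly in $L^2$. The operator norm of $Du_j\,g^{-1/2}$ is at most $1+d_{u_j}$. By convexity, that of $A:=Du\,g^{-1/2}$ is at most 1 almost everywhere. Moreover, $\det Du_j\to\sqrt{\det g}$ in $L^1$, and the Jacobians of $u_j$ and $u$ have integral 1. Hence
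\[
\int_T\det A\,\sqrt{\det g}=1=\int_T\sqrt{\det g}.
\]
It follows that $A\in\SO$ almost everywhere. Thus $u_*g=I$, and the theorem holds with $h=0$.

Suppose now that $m>0$. Lemma \ref{trunc} gives a bi-Lipschitz map $u\in\U$ with $d_u\leq C\delta$ and $E(u)\leq(1+C/J)m$. Write $u_*g=I+h$. The matrix $A=Du\,g^{-1/2}$ has positive determinant and satisfies $AA^T=(I+h\circ u)^{-1}$. Therefore
\[
A=(I+h\circ u)^{-1/2}R,\qquad\|h\|_{L^\infty}\leq C\delta,\qquad|\det Du-1|\leq C\delta,
\]
where $R$ takes values in $\SO$. We compare $u$ with $v:=u+X\circ u\in\U$, where $X$ is as in (\ref{gauge}). We have
\[
d_u\circ u^{-1}=\dist\big((I+h)^{-1/2},\SO\big),\qquad d_v\circ u^{-1}=\dist\big((I+DX)(I+h)^{-1/2},\SO\big).
\]
Every matrix $N$ satisfies $\dist(I+N,\SO)=\frac12|N+N^T|+O(|N|^2)$. Hence
\[
d_u\circ u^{-1}\geq\tfrac12|h|-C|h|^2,\qquad d_v\circ u^{-1}\leq\tfrac12|Ph|+C\big(|h|^2+|DX|^2\big).
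\]
By (\ref{gauge}), the quadratic terms have $L^2$-norm at most $C\|h\|_{L^4}^2\leq C\delta\|h\|_{L^2}$. Changing variables by $u$, we obtain
\[
(1-C\delta)\|h\|_{L^2}^2\leq4E(u)\leq4\Big(1+\frac CJ\Big)E(v)\leq\Big(1+\frac CJ\Big)\big(\|Ph\|_{L^2}^2+C\delta\|h\|_{L^2}^2\big).
\]
Since $P$ is an orthogonal projection, this yields
\[
\|h-Ph\|_{L^2}^2\leq C\big(J^{-1}+2^J\epsilon\big)\|h\|_{L^2}^2 .
\]
The theorem follows by choosing first $J$ large and then $\epsilon$ small.
\end{proof}

\section{The variational principle}

Averaging over a family of parallel loops goes back to Loewner. For the use of the coarea formula with maps to tori, see also \cite{bcik}.

\begin{proof}[Proof of Proposition \ref{prop1}]
The fibers of $\pi_k$ have $g_0$-length 1, so the flat quotient $B_k$ has volume $\vol(g_0)$. Its volume form pulls back to $\imath_k\mu$, where $\mu$ is the Euclidean volume form of $T$. Set $F:=\id+\eta$ and $Y:=\adj(DF)k$. Then
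\begin{equation}\label{piola}
F^*(\imath_k\mu)=\imath_Y\mu .
\end{equation}
Hence $Y$ is tangent to the fibers of $\pi_k\circ F$, and its Euclidean norm is the Jacobian of this map. The coarea formula, applied to the function $|Y|_g/|Y|$ on $\{Y\neq0\}$, shows that the mean of $S_k$ is $L_k(g,\eta)$.

By Sard's theorem, almost every fiber of $\pi_k\circ F$ is a closed oriented one-manifold. Since $F$ is homotopic to the identity, this fiber represents the non-zero class $k\in H_1(T;\Z)$. One of its components is therefore non-contractible, and $S_k\geq\sys(g)$ almost everywhere.

Thus $\sys(g)\leq L_k(g,\eta)$ for smooth $\eta$. As $\adj$ is a polynomial of degree $n-1$, this extends by density to all $\eta\in W^{1,n}$. Finally, lift $u$ to an element of $\U$. For every vector $V$ we have $|\adj(Du)V|_g=|\det Du|\,|V|_{(u_*g)\circ u}$. The chain rule and a change of variables then give
\[
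L_k(u_*g,\eta)=L_k(g,F\circ u-\id)\geq\sys(g).\qedhere
\]
\end{proof}

\section{The volume formula}

\begin{proof}[Proof of Proposition \ref{prop2}]
Let $V=zk+V^\perp$ with $V^\perp\perp k$, and let $|h|\leq1/2$. Then
\[
|k+V|_{I+h}^2=1+\big(2z+h[k]\big)+\big(z^2+|V^\perp|^2+2z\,h[k]+2\,hk\cdot V^\perp\big)+h[V].
\]
Expanding the square root, we find
\begin{equation}\label{taylor}
\begin{split}
|k+V|_{I+h}=1+z+\frac12h[k]&-\frac12\Big(\frac14h[k]^2-z\,h[k]-2\,hk\cdot V^\perp-|V^\perp|^2\Big)\\&+O\big(|h|^3+|V|^3\big).
\end{split}
\end{equation}
For $|V|\leq1/2$ this is Taylor's formula. For $|V|\geq1/2$ it holds because every term is $O(|V|^3)$.

We apply (\ref{taylor}) to $V:=\adj(I+N)k-k$ with $N:=D\eta_k$. This vector field has mean zero. Indeed, for smooth $\eta_k$ the form (\ref{piola}) is cohomologous to $\imath_k\mu$, and the general case follows by density. So the term $z$ in (\ref{taylor}) integrates to zero. Moreover,
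\[
V=(\tr N)k-Nk+O\big(|N|^2+|N|^n\big).
\]
By Young's inequality, the bracket in (\ref{taylor}) differs from $p_k(h,N)$ by $O(|h|^3+|N|^3+|N|^{3n})$, and $|V|^3$ obeys the same bound. This proves (\ref{length}).

Since $w$ is a weight, $\sum_kw_k\bar h[k]=\tr\bar h$. Identity (\ref{volume}) follows by comparing the weighted sum of the identities (\ref{length}) with the integral of
\[
\sqrt{\det(I+h)}=1+\frac12\tr h+\frac12\Big(\frac14(\tr h)^2-\frac12|h|^2\Big)+O(|h|^3).\qedhere
\]
\end{proof}

\section{The systolic inequality}\label{syssec}

The best way of bending the fibers of $\pi_k$ at the frequency $\xi$ involves a division by $\xi\cdot k$. The next lemma replaces it by a choice that is smooth in $\xi$, which is why no derivatives are lost.

\begin{lem}\label{symbol}
Let $w$ be a weight with positive entries such that $D_w(\xi,h)>\frac12|h|^2$ for every test pair with $h\neq0$. Then there are $c>0$ and smooth odd maps $B^k:S^{n-1}\to\mathrm{Hom}(\Sym,\R^n)$, $k\in\M$, such that
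\begin{equation}\label{coercive}
Q_w\Big(h,\big((B^k(\xi)h)\otimes\xi\big)_{k\in\M}\Big)\geq c\,|h|^2\qquad\mbox{whenever }h\xi=0 .
\end{equation}
Moreover, $\sigma(\Lambda)\geq\frac12+c$.
\end{lem}

\begin{proof}
Let $h\xi=0$. For $N=e\otimes\xi$ we have $Z=(e\cdot\xi)k-(\xi\cdot k)e$, which depends only on the component of $e$ orthogonal to $k$. For $e\perp k$ we get
\[
p_k(h,e\otimes\xi)=\frac14h[k]^2-h[k]\,(e\cdot\xi)+2(\xi\cdot k)\,hk\cdot e-(\xi\cdot k)^2|e|^2 .
\]
If $\xi\cdot k\neq0$, we introduce the vector
\begin{equation}\label{Xk}
X_k(\xi,h):=hk-\frac{h[k]}{2\,\xi\cdot k}\,\xi,\qquad|X_k(\xi,h)|^2=|hk|^2+\frac{h[k]^2}{4(\xi\cdot k)^2}.
\end{equation}
Since $X_k\cdot k=\frac12h[k]$, completing the square gives
\begin{equation}\label{square}
p_k(h,e\otimes\xi)=
\begin{cases}
|X_k|^2-\big|X_k^\perp-(\xi\cdot k)e\big|^2&\mbox{if }\xi\cdot k\neq0,\\[2pt]
\frac14h[k]^2-h[k]\,(e\cdot\xi)&\mbox{if }\xi\cdot k=0 .
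\end{cases}
\end{equation}

Fix $\xi_0\in S^{n-1}$ and $\lambda>0$. Choose $e_k:=X_k(\xi_0,h)^\perp/(\xi_0\cdot k)$ if $\xi_0\cdot k\neq0$, and $e_k:=-\lambda\,h[k]\,\xi_0$ otherwise. These vectors depend linearly on $h\in\Sym$. On the space $\{h\xi_0=0\}$, we have
\[
Q_w\big(h,(e_k\otimes\xi_0)\big)=D_w(\xi_0,h)-\frac12|h|^2+\Big(\lambda+\frac14\Big)\sum_{k\in\M\cap\xi_0^\perp}w_k\,h[k]^2,
\]
where $D_w$ is given by the same formula as for test pairs. The last sum is non-negative and vanishes exactly on test pairs, where the remaining part is positive definite by assumption. Hence the whole form is positive definite for $\lambda$ large.

By continuity, the same linear maps $h\mapsto e_k$ make $Q_w(h,(e_k\otimes\xi))$ uniformly positive definite on $\{h\xi=0\}$ for all $\xi$ near $\xi_0$. Finitely many such neighborhoods cover the sphere. Since $Q_w$ is concave in $(N_k)$, a partition of unity yields smooth maps $B^k$ satisfying (\ref{coercive}). The maps $\xi\mapsto-B^k(-\xi)$ satisfy (\ref{coercive}) too, and by concavity so do the odd parts of the $B^k$.

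Finally, (\ref{square}) shows that for a test pair the left-hand side of (\ref{coercive}) is at most $D_w(\xi,h)-\frac12|h|^2$. This proves the last claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1} (i)]
Choose a weight for which the infimum defining $\sigma(\Lambda)$ exceeds $1/2$. Since $D_w$ is non-negative and affine in $w$, this remains true after taking a convex combination with a small amount of a weight with positive entries. We obtain a weight $w$ to which Lemma \ref{symbol} applies, and we fix $c$ and the maps $B^k$.

Let $\theta\leq1/2$ be a small positive number. Rescaling $g$ so that $\vol(g)=\vol(g_0)$ increases $\|g-g_0\|_{C^0}$ at most by a constant factor. For $\epsilon$ small, Theorem \ref{main2} then gives $u$ and $h$. We assume that $\sys(g)\geq1$ and we must show that $g$ is isometric to $g_0$.

Set $h^0:=Ph-\bar h$. By Lemma \ref{mult}, applied to the odd symbols $h\mapsto B^k(\xi)(\Pi_\xi h\Pi_\xi)$, there are maps $\eta_k$ with
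\[
\widehat{D\eta_k}(\zeta)=\big(B^k(\xi)\widehat{h^0}(\zeta)\big)\otimes\xi,\qquad\|D\eta_k\|_{L^p}\leq C\|h\|_{L^p}\quad\mbox{for }p=2,3,3n .
\]
Since $\|h\|_{L^\infty}\leq\theta$, the remainder in Proposition \ref{prop2} satisfies
\begin{equation}\label{rem}
\mathcal R\leq C\theta\|h\|_{L^2}^2 .
\end{equation}
Parseval's identity and (\ref{coercive}), applied to the real and imaginary parts of the Fourier coefficients, give
\[
\int_TQ_w\big(Ph,(D\eta_k)\big)\geq Q_w(\bar h,0)+c\|h^0\|_{L^2}^2\geq c\|Ph\|_{L^2}^2-C|\bar h|^2 .
\]
As $\|h-Ph\|_{L^2}\leq\theta\|h\|_{L^2}$, it follows that
\begin{equation}\label{Qbound}
\int_TQ_w\big(h,(D\eta_k)\big)\geq(c-C\theta)\|h\|_{L^2}^2-C|\bar h|^2 .
\end{equation}

By Proposition \ref{prop1}, all the numbers $L_k=L_k(I+h,\eta_k)$ are at least 1. Setting $\Delta:=\sum_kw_k(L_k-1)$, we deduce that $0\leq L_k-1\leq C\Delta$. By (\ref{length}) and (\ref{rem}), we then have $|\bar h[k]|\leq C(\Delta+\|h\|_{L^2}^2)$ for every $k\in\M$. Since $\Lambda$ is perfect, $|\bar h|$ satisfies a bound of the same form. Together with $|\bar h|\leq\theta$, this gives
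\begin{equation}\label{mean}
|\bar h|^2\leq C\theta\big(\Delta+\|h\|_{L^2}^2\big).
\end{equation}
The left-hand side of (\ref{volume}) equals 1. Inserting (\ref{rem}), (\ref{Qbound}) and (\ref{mean}) into that identity, we get
\[
0\geq(1-C\theta)\,\Delta+\Big(\frac c2-C\theta\Big)\|h\|_{L^2}^2 .
\]
If $\theta$ is small enough, this forces $h=0$. The differential of $u:(T,g)\to(T,g_0)$ is then an isometry almost everywhere, so $u$ and $u^{-1}$ are 1-Lipschitz. By the Myers--Steenrod theorem, $u$ is a smooth isometry.
\end{proof}

\section{Oscillating metrics}\label{oscsec}

\begin{proof}[Proof of Theorem \ref{main1} (ii)]
For every $w\in\W$ there is a test pair with $|h|=1$ and $D_w(\xi,h)<1/2$. By compactness, finitely many pairs $(\xi_i,h_i)$ suffice for all $w$. Since $D_w$ is affine in $w$, the minimax theorem gives a convex combination of the functions $w\mapsto D_w(\xi_i,h_i)$ that is less than $1/2$ on all of $\W$. Absorbing the coefficients into the $h_i$, we find $\beta>0$ with
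\begin{equation}\label{negative}
\sum_i\Big(D_w(\xi_i,h_i)-\frac12|h_i|^2\Big)<-\beta\qquad\forall\,w\in\W .
\end{equation}

We may assume that each $\xi_i$ is proportional to a vector of $\Lambda^*$. Indeed, such directions are dense in the orthogonal complement of $\M\cap\xi_i^\perp$. If $\xi'$ is one of them and is close to $\xi_i$, then it is orthogonal to the same minimal vectors as $\xi_i$. So $(\xi',\Pi_{\xi'}h_i\Pi_{\xi'})$ is a test pair, and replacing $(\xi_i,h_i)$ by it preserves (\ref{negative}).

Choose inductively positive multiples $\zeta_i\in2\pi\Lambda^*$ of $\xi_i$ such that the numbers $|\zeta_i|$ are distinct and, for each $k\in\M$, so are the non-zero numbers among the $|\zeta_i\cdot k|$. With the notation (\ref{Xk}), set
\[
H(x):=\sqrt2\sum_i\cos(\zeta_i\cdot x)\,h_i,\qquad G_k:=\sum_{i\,:\,\xi_i\cdot k\neq0}|X_k(\xi_i,h_i)|^2 .
\]
By linear programming duality, there is $A\in\Sym$ with
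\[
A[k]\geq G_k\quad\forall\,k\in\M,\qquad\tr A=\max_{w\in\W}\sum_{k}w_kG_k .
\]
We define $g_t:=I+tH+t^2A$. By (\ref{Xk}) and (\ref{negative}),
\begin{equation}\label{lessvol}
\frac{\vol(g_t)}{\vol(g_0)}=1+\frac{t^2}2\Big(\tr A+\sum_i\big(\tfrac14(\tr h_i)^2-\tfrac12|h_i|^2\big)\Big)+O(t^3)\leq1-\frac\beta2t^2+O(t^3).
\end{equation}

It remains to bound the systole. For $t$ small, loops whose class is neither zero nor minimal have length greater than 1. Consider a loop in the class $k\in\M$, parametrized on $[0,1]$ with constant $g_t$-speed. Write its lift as $\gamma(s)=x+sk+y(s)$ with $y(0)=y(1)=0$, and set $\nu:=\|y'\|_{L^2}$, so that $|y|\leq\nu$. Its length $\ell$ satisfies
\[
\ell^2=\int_0^1g_t(\gamma)[\gamma']\,ds=1+\nu^2+t^2A[k]+t\int_0^1\big(\phi+\nabla\phi\cdot y+2Hk\cdot y'\big)\,ds+O(t\nu^2),
\]
where $\phi:=H[k]$, and $\phi$, $\nabla\phi$ and $H$ are evaluated at $x+sk$.

An index $i$ with $\xi_i\cdot k=0$ does not contribute to the last integral, because $h_i[k]=0$ and $\cos(\zeta_i\cdot(x+sk))$ is constant in $s$. For any other index, the corresponding summand $\phi_i$ of $\phi$ has mean zero in $s$ and satisfies $\nabla\phi_i=(\xi_i\cdot k)^{-1}\frac{d\phi_i}{ds}\,\xi_i$. After an integration by parts, the integral becomes $2\int_0^1W\cdot y'\,ds$, where
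\[
W(s):=\sqrt2\sum_{i\,:\,\xi_i\cdot k\neq0}\cos\big(\zeta_i\cdot(x+sk)\big)X_k(\xi_i,h_i).
\]
The frequencies in this sum are distinct, so $\|W\|_{L^2}^2=G_k$ for every $x$. Therefore
\[
\ell^2\geq1+(1-Ct)\nu^2-2t\sqrt{G_k}\,\nu+t^2G_k\geq1-Ct^3 .
\]
Thus $\sys(g_t)\geq1-Ct^3$, and (\ref{lessvol}) gives $\rs(g_t)>\rs(g_0)$ for all small $t>0$.
\end{proof}

\section{The stiffness of some lattices}\label{latsec}

\begin{proof}[Proof of Corollary \ref{cor1}]
In each case we show that $\Lambda$ is extreme and that $\sigma(\Lambda)>1/2$.

(a) The set $\Phi=\pm\M$ is an irreducible root system; see \cite{hum} for the facts used below. Let $\kappa=|\Phi|/n$ be its Coxeter number. The Weyl group acts irreducibly, so $w_k=2/\kappa$ is a weight. The sum of the simple roots along any path in the Dynkin diagram is a root. By induction on the length of the path, a quadratic form vanishing on $\Phi$ is zero. Hence $\Lambda$ is perfect and eutactic.

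Let $(\xi,h)$ be a test pair with $h\neq0$. After applying an element of the Weyl group, $\xi$ lies in the closed fundamental chamber. Then $\Phi\cap\xi^\perp$ is generated by the simple roots orthogonal to $\xi$. Let $\Phi_1,\dots,\Phi_r$ be its irreducible components, $\kappa_i$ their Coxeter numbers, and $P_i$ the orthogonal projections onto their spans. Set $P_0:=I-\sum_{i\geq1}P_i$ and $\kappa_0:=0$. The previous paragraph, applied to each component, gives
\[
\sum_{k\in\M\cap\xi^\perp}w_k\,k\otimes k=\sum_{i=0}^r\frac{\kappa_i}{\kappa}P_i,\qquad P_ihP_i=0\quad\forall\,i\geq1 .
\]
The highest root of $\Phi$ has height $\kappa-1$. Its coefficients with respect to the simple roots are positive and dominate those of the highest root of each $\Phi_i$. These roots have disjoint supports, and some simple root lies in none of the $\Phi_i$. Hence $\kappa-1\geq1+\sum_{i\geq1}(\kappa_i-1)$, and in particular $\kappa_i+\kappa_j\leq\kappa$ for $0\leq i<j\leq r$. Therefore
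\[
\sum_{k\in\M\cap\xi^\perp}w_k|hk|^2=\sum_{i,j=0}^r\frac{\kappa_i+\kappa_j}{2\kappa}\,|P_ihP_j|^2\leq\frac12|h|^2 .
\]
Since $\sum_{k\in\M}w_k|hk|^2=|h|^2$, the terms $w_k|hk|^2$ in $D_w(\xi,h)$ add up to at least $\frac12|h|^2$. By perfection, $h[k]\neq0$ for some $k\in\M$, and this vector is not orthogonal to $\xi$. So $D_w(\xi,h)>\frac12|h|^2$, and Lemma \ref{symbol} gives $\sigma(\Lambda)>1/2$.

(b) Here $w_k=n/|\M|$ is a weight. The moments of degree four of the sphere give
\[
a:=\sum_{k\in\M}w_k\,h[k]^2=\frac{2|h|^2+(\tr h)^2}{n+2}\qquad\forall\,h\in\Sym,
\]
so $\Lambda$ is perfect, as observed by Venkov \cite{ven}. If $h\xi=0$, the moments of degree six give $\sum_kw_k\,h[k]^2(\xi\cdot k)^2=a/(n+4)$. For a test pair, only vectors outside of $\xi^\perp$ contribute to these two sums. By the Cauchy--Schwarz inequality,
\[
D_w(\xi,h)\geq\frac14\sum_{k\in\M\setminus\xi^\perp}w_k\frac{h[k]^2}{(\xi\cdot k)^2}\geq\frac{n+4}4\,a\geq\frac{n+4}{2(n+2)}\,|h|^2 .
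\]

(c) A lattice is perfect and eutactic exactly when $I$ is an interior point of the cone spanned by the matrices $k\otimes k$, and this property persists when minimal vectors are added. Let $\Lambda'\subset\Lambda$ be the given sublattice. A weight of $\Lambda'$ extends by zero to a weight of $\Lambda$, and a test pair of $\Lambda$ is a test pair of $\Lambda'$. Hence $\sigma(\Lambda)\geq\sigma(\Lambda')$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
Up to similarity, the only densest lattices in dimensions $2,\dots,8$ are $A_2$, $A_3$, $D_4$, $D_5$, $E_6$, $E_7$ and $E_8$, see \cite{cs}. The only one in dimension 24 is the Leech lattice \cite{ck}. All of them are covered by Corollary \ref{cor1}.

If the claim fails, there are lattices $\Lambda_j$ of minimal length 1 and metrics $g_j$ on $\R^n/\Lambda_j$ with $\|g_j-I\|_{C^0}\to0$ and $\rs(g_j)\geq\gamma_n^{n/2}$, none of which is the flat metric of a densest lattice. The systolic ratios of the flat tori $\R^n/\Lambda_j$ tend to $\gamma_n^{n/2}$. By Mahler's compactness theorem, along a subsequence we have $\Lambda_j=F_j\Lambda$, where $\Lambda$ is a densest lattice and the linear maps $F_j$ tend to $I$. The metrics $F_j^*g_j$ on $\R^n/\Lambda$ converge to $g_0$ in $C^0$, which contradicts Corollary \ref{cor1}.
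\end{proof}

\begin{proof}[Proof of Corollary \ref{cor3}]
Let $N:=n+1\geq10$ and $\mathbf 1:=(1,\dots,1)\in\R^N$. Let $\Lambda$ be the orthogonal projection to $\mathbf 1^\perp$ of the set of vectors in $\Z^N$ with even coordinate sum. This is Coxeter's extreme lattice $A_n^{N/2}$, see \cite{cox}. We identify $\Sym$ with the space of symmetric $N\times N$ matrices $h$ with $h\mathbf 1=0$.

If the coordinate sum of an integer vector is congruent to $j\in\{1,\dots,N-1\}$ modulo $N$, then its projection has squared length at least $j(N-j)/N$, with equality only for projections of vectors with entries in $\{0,1\}$. If the sum is congruent to 0, the projection vanishes or has squared length at least 2. Since $N$ is even, the minimal vectors of $\Lambda$ are therefore, up to sign,
\[
k_{ij}:=e_i+e_j-\frac2N\mathbf 1\quad(i<j),\qquad|k_{ij}|^2=\frac{2(N-2)}N .
\]
We have $h[k_{ij}]=h_{ii}+h_{jj}+2h_{ij}$. If all these numbers vanish, summing over $j\neq i$ gives $(N-4)h_{ii}+\tr h=0$ for every $i$, and hence $h=0$. So $\Lambda$ is perfect, and the $\binom N2$ matrices $k_{ij}\otimes k_{ij}$ form a basis of $\Sym$. The symmetric group acts irreducibly on $\mathbf 1^\perp$, so after rescaling $\Lambda$ the constant $w_k=2/N$ is a weight, and it is the only one.

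Set $b:=(N-6)/2\geq2$ and $\xi:=(e_1-e_2)/\sqrt2$. Choose $v_3,\dots,v_N$ with $\sum v_j=0$ and $\sum v_j^2=1$. We define a symmetric matrix $h$ by $h_{11}=h_{12}=h_{22}=0$ and
\[
h_{1j}=h_{2j}=b\,v_j,\qquad h_{jj}=2v_j,\qquad h_{ij}=-(v_i+v_j)\qquad(i,j\geq3,\ i\neq j).
\]
Then $h\mathbf 1=0$ and $h\xi=0$. The minimal vectors orthogonal to $\xi$ are $k_{12}$ and the $k_{ij}$ with $i,j\geq3$, and $h[\,\cdot\,]$ vanishes on them. So $(\xi,h)$ is a test pair, with
\[
\tr h=0,\qquad|h|^2=4b^2+2(N-2)=4b^2+4b+8 .
\]
The other minimal vectors are $k_{1j}$ and $k_{2j}$ with $j\geq3$. The vector $hk_{1j}=hk_{2j}$ has the entry $bv_j$ in positions 1 and 2, the entry $(b+2)v_j$ in position $j$, and the entry $(b-1)v_i-v_j$ in every other position $i$. Hence
\[
\sum_{j\geq3}|hk_{1j}|^2=2b^3+2b^2+4b+8,\qquad h[k_{1j}]=2(b+1)v_j,\qquad(\xi\cdot k_{1j})^2=\frac12,
\]
and the same holds for $k_{2j}$. The summands of $D_w$ are homogeneous of degree two in $k$, and $2w_k/|k_{ij}|^2=1/(b+2)$. We conclude that
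\[
D_w(\xi,h)-\frac12|h|^2=\frac{2b^3+2b^2+4b+8+2(b+1)^2}{b+2}-(2b^2+2b+4)=-\frac{2(b^2-1)}{b+2}<0 .
\]
Thus $\sigma(\Lambda)<1/2$, and Theorem \ref{main1} (ii) applies.
\end{proof}

\end{document}
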